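# A Banach space on which every operator is a scalar plus a nuclear operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable infinite-dimensional Banach space on which every bounded operator is a scalar multiple of the identity plus a nuclear operator. In fact we construct continuum many such spaces, and every bounded operator between two different ones is nuclear. This disproves Grothendieck's conjecture that there is a non-nuclear operator between any two infinite-dimensional Banach spaces. The spaces have cotype 2 and the Schur property.

## 1. Introduction

An operator $T:X\to Y$ is *nuclear* if $T=\sum_n x_n^*\otimes y_n$ with $\sum_n\|x_n^*\|\|y_n\|<\infty$. The infimum of these sums is the nuclear norm $\nu(T)$. Nuclear operators are the ones that the Hahn–Banach theorem and completeness provide in every pair of spaces. They form the smallest Banach operator ideal; in particular, they are absolutely summing. Two classical problems ask whether any other operators must exist.

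**Grothendieck's problem** ([Gr]; see [SR]). If every bounded operator from $X$ to $Y$ is nuclear, must $X$ or $Y$ be finite-dimensional?

**The scalar-plus-nuclear problem.** Is there an infinite-dimensional Banach space on which every bounded operator is a multiple of the identity plus a nuclear operator?

### Previous results

One line of work, going back to Lindenstrauss and Pełczyński [LP], produces non-summing operators under geometric hypotheses. Davis and Johnson [DJ] did this for superreflexive domains. Botelho, Pellegrino and Rueda [BPR] showed that for infinite-dimensional $X,Y$ there is an approximable operator $X\to Y$ that is not absolutely summing, unless both spaces have cotype $2+\varepsilon$ for every $\varepsilon>0$. Here *approximable* means a norm limit of finite-rank operators. This leaves both problems open only at the endpoint of the cotype scale.

In the opposite direction, the best results were the following.

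* Pisier [P1; P2, Chapter 10] constructed a space $P$ on which every *approximable* operator is nuclear.
* John [J] showed that every *compact* operator from $P$ to $P^*$ is nuclear.
* Gowers and Maurey [GM] constructed a space on which every operator is a scalar plus a *strictly singular* operator.
* Argyros and Haydon [AH] constructed a space on which every operator is a scalar plus a *compact* operator. It is an $\mathcal L_\infty$-space and has no finite cotype, so it carries compact non-nuclear operators.

To my knowledge both problems have remained open. We solve both.

### The new result

**Theorem.** *Over either the real or the complex field, there are a constant $C$ and a family $(X(\alpha))$ of continuum many separable infinite-dimensional Banach spaces, each with cotype 2 and the Schur property, such that:*

**(a)** *for every bounded operator $T$ on $X(\alpha)$ there is a scalar $\lambda$ such that $T-\lambda I$ is nuclear and $\nu(T-\lambda I)\le C\|T\|$;*

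**(b)** *if $\alpha\neq\beta$, every bounded operator $T:X(\alpha)\to X(\beta)$ is nuclear and $\nu(T)\le C\|T\|$.*

In particular, every compact operator on $X(\alpha)$ is nuclear. For $\alpha\ne\beta$, every Banach operator ideal contains all operators from $X(\alpha)$ to $X(\beta)$. Part (a) also gives a solution of the scalar-plus-compact problem that is independent of [AH].

### Method and credits

We use the iterated pushouts of Kislyakov [Ki], Pisier [P1] and Bourgain–Pisier [BP]. At each step a finite-dimensional $L_1$-space is glued to the space already built. The gluing subspaces come from random Kashin-type decompositions [Ka] of rapidly increasing size. The use of random spaces to exclude operators goes back to Gluskin [Gl].

The main new point is that pieces of different sizes interact only through 2-summing operators, with a bound independent of the number of steps. This rests on a splitting property of random subspaces (Proposition 5). It is an $L_1$ analogue of the product expansion of random codes [KP]. It forces each operator to leave every Euclidean subspace invariant up to a square-summable error. Such an operator must be a scalar plus a 2-summing operator.

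Lemma 1 and Proposition 12 adapt arguments of Pisier [P1], and Lemma 8 is essentially in [BP]. Their proofs are included. Scalars are real until Section 8.

## 2. Preliminaries

We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. The norm of $\ell_2^n$ is $|\cdot|$ and its unit vector basis is $(e_i)$. The 2-summing norm is
$$\pi_2(T)=\sup\Big\{\Big(\sum_i\|Twe_i\|^2\Big)^{1/2}:\ n\ge1,\ w:\ell_2^n\to X,\ \|w\|\le1\Big\}.$$

We use Dvoretzky's theorem, the equivalence of the first and second moments of Gaussian vectors, and two facts about $\pi_2$. All of these can be found in [DJT].

* Every 2-summing $T$ factors as $BA$ through a Hilbert space, with $\|B\|\pi_2(A)\le\pi_2(T)$.
* If $v:\ell_2^n\to X$ and $A:X\to\ell_2^n$, then $|\operatorname{tr}(Av)|\le\pi_2(A)\pi_2(v)$.

Every finite set $\Omega$ carries the uniform probability. For a function $F:\Omega\to E$ with values in a normed space, $\|F\|_p$ is its norm in $L_p(\Omega;E)$. We define
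$$\widehat F:L_2(\Omega)\to E,\qquad \widehat Ff=\mathbb E(fF).$$
For a subspace $V\subset L_2(\Omega)$, let $V\otimes E$ be the space of functions $\sum f_ix_i$ with $f_i\in V$ and $x_i\in E$. Thus $F\in V\otimes E$ if and only if $\widehat F$ vanishes on $V^\perp$. The span of the coordinate functions $r_1,\dots,r_n$ on $\{-1,1\}^n$ is denoted by $\mathrm{Rad}_n$.

Let $g_1,g_2,\dots$ be independent standard Gaussian variables. Let $C(E)$ be the least constant $C\ge1$ such that
$$\Big(\sum\|x_i\|^2\Big)^{1/2}\le C\,\mathbb E\Big\|\sum g_ix_i\Big\|$$
for all finite sequences in $E$. By Minkowski's inequality, $C(L_1(\Omega))\le\sqrt{\pi/2}$.

Let $Z$ be a square-integrable random vector in a finite-dimensional space $E$. Put $\ell(Z)=\mathbb E\|G\|$, where $G$ is the centred Gaussian vector with $\mathbb E\,x^*(G)^2=\mathbb E\,x^*(Z)^2$ for all $x^*\in E^*$. If $Z=\sum f_ix_i$ with $(f_i)$ orthonormal, then $\ell(Z)=\mathbb E\|\sum g_ix_i\|$. We need three elementary facts:
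$$\mathbb E\,x^*(Z)^2\le a^2\,\mathbb E\,x^*(Z')^2\ \text{ for all }x^*\quad\Longrightarrow\quad \ell(Z)\le a\,\ell(Z'),\tag{2.1}$$
$$\mathbb E\|Z\|\le(\mathbb E\|Z\|^2)^{1/2}\le C(E)\,\ell(Z),\tag{2.2}$$
$$\pi_2(\widehat F)\le C(E)\,\ell(F)\qquad(F:\Omega\to E).\tag{2.3}$$
For (2.1), the Gaussian vector with the larger covariance is distributed as the other one plus an independent centred Gaussian vector. For (2.2), expand a simple $Z$ in the normalized indicators of its level sets, and then approximate. For (2.3), if $\|w:\ell_2^n\to L_2(\Omega)\|\le1$, then (2.1) gives $\mathbb E\|\sum g_i\widehat Fwe_i\|\le\ell(F)$.

For $0<\varepsilon<1$, $P_\varepsilon$ denotes the Ornstein–Uhlenbeck operator on Gaussian space, or the noise operator on $\{-1,1\}^n$. It multiplies the Hermite or Walsh component of degree $m$ by $\varepsilon^m$. It is a contraction on every vector-valued $L_p$.

**Lemma 1.** *Let $E$ be finite-dimensional, and let $H\subset E$ be $D$-isomorphic to a Hilbert space. Any $y_1,\dots,y_n\in E/H$ have preimages $x_1,\dots,x_n\in E$ with*
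$$\mathbb E\Big\|\sum g_ix_i\Big\|\lesssim\sqrt D\ \mathbb E\Big\|\sum g_iy_i\Big\|.$$
*Consequently $C(E/H)\lesssim\sqrt D\,C(E)$.*

*Proof.* Choose a Borel map $b:\mathbb R^n\to E$ such that $b(g)$ is a preimage of $\sum g_iy_i$ of at most twice its norm. Replacing $b$ by its odd part, we may assume that $b$ is odd. Put $x_i=\mathbb E(g_ib)$, which is a preimage of $y_i$. Put $G=\sum g_ix_i$ and $h=b-G$.

The function $h$ takes values in $H$, and its Hermite expansion has only degrees at least 3. Hence $\|P_\varepsilon h\|_2\le D\varepsilon^3\|h\|_2$. Since $P_\varepsilon b=\varepsilon G+P_\varepsilon h$,
$$\varepsilon\|G\|_2\le\|b\|_2+D\varepsilon^3\big(\|b\|_2+\|G\|_2\big).$$
Taking $\varepsilon=(2D)^{-1/2}$ gives $\|G\|_2\le4\sqrt D\,\|b\|_2$. The equivalence of Gaussian moments finishes the proof. ∎

## 3. Random subspaces

For $r:\Omega\to\{-1,1\}^k$, let $W_r$ be the space of real functions on $\Omega$ that depend only on $r$. We write $\operatorname{dist}_1$ for distance in $L_1(\Omega)$.

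**Lemma 2.** *There is a universal $\delta\in(0,1/160)$ with the following property. Fix $d$. Let $N=|\Omega|$ be divisible by 3, and let $V\subset L_2(\Omega)$ be a uniformly random subspace of dimension $2N/3$. With probability tending to 1 as $N\to\infty$,*
$$\sum_{i=1}^k\operatorname{dist}_1(f_i,W_r)\ge\delta k\tag{3.1}$$
*for all $k\le d$, all $r:\Omega\to\{-1,1\}^k$ and all orthonormal $f_1,\dots,f_k\in V$.*

*Proof.* Write $V=UV_0$, where $V_0$ is fixed and $U$ is a Haar-distributed orthogonal map. Put $\rho=20\delta$. First fix $k$, $r$ and an orthonormal $k$-tuple in $V_0$. Let $v_1,\dots,v_k$ be its image under $U$.

Condition on $v_1,\dots,v_{i-1}$, and let $\Pi$ be the orthogonal projection onto their orthogonal complement. We can realize $v_i$ as $\Pi\xi/\|\Pi\xi\|_2$, where $\xi\in\mathbb R^\Omega$ has independent standard Gaussian coordinates. This direction is independent of $\|\xi\|_2$. Also $\mathbb P(\|\xi\|_2\le2)\ge3/4$, because $\mathbb E\|\xi\|_2^2=1$.

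Let $W'=W_r+\operatorname{span}(v_1,\dots,v_{i-1})$, so that $\dim W'\le2^d+d$. Suppose that $\operatorname{dist}_1(v_i,W_r)\le\rho$ and $\|\xi\|_2\le2$. Then $\xi$ is within $L_1$-distance $2\rho$ of a point of $W'$ of $L_1$-norm at most 3. The set of such points has a $\rho$-net of size at most $(1+6/\rho)^{2^d+d}$. Any $L_1$-ball of radius $3\rho$ has Gaussian measure at most
$$(2\pi)^{-N/2}\frac{(6\rho N)^N}{N!}\le(7\rho)^N.$$
Therefore, for $N$ large in terms of $d$ and $\rho$,
$$\mathbb P\big(\operatorname{dist}_1(v_i,W_r)\le\rho\mid v_1,\dots,v_{i-1}\big)\le\tfrac43(1+6/\rho)^{2^d+d}(7\rho)^N\le(160\delta)^N.$$
If $\sum_i\operatorname{dist}_1(v_i,W_r)<2\delta k$, then at least $9k/10$ of the summands are at most $\rho$. This event therefore has probability at most $2^k(160\delta)^{9kN/10}$.

In the metric $\max_i\|f_i-f_i'\|_2$, the set of orthonormal $k$-tuples in $V_0$ contains a $\delta$-net of size at most $(3/\delta)^{2kN/3}$. There are $2^{kN}$ maps $r$. If (3.1) fails, the event just estimated occurs for some $k$, some $r$ and some member of the net. The probability of failure is thus at most
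$$\sum_{k=1}^d\Big[4\,(3/\delta)^{2/3}(160\delta)^{9/10}\Big]^{kN}.$$
Since $9/10>2/3$, we can choose $\delta$ so that the bracket is at most $1/2$. ∎

Fix this $\delta$ and put $c=\delta\sqrt{2/\pi}$.

**Definition.** A subspace $V\subset L_2(\Omega)$ is *$d$-good* if the following holds for all $k\le d$ and all orthonormal $f_1,\dots,f_k\in V$. There is a coupling of a uniform point $t\in\Omega$ with a standard Gaussian vector $g\in\mathbb R^k$ such that
$$\big(\mathbb E\,f_i(t)g_j\big)_{i,j\le k}=c\,I_k.$$
*Good* means 1-good.

It is essential that $c$ does not depend on $d$. The couplings below are built one coordinate at a time, an idea suggested by the proof of Talagrand's transportation inequality [T].

**Proposition 3.**

*(i) $\mathrm{Rad}_n$ is $d$-good for all $n$ and $d$.*

*(ii) For every $d$ there are arbitrarily large sets $\Omega$ with an orthogonal decomposition $L_2(\Omega)=S\oplus R\oplus R'$ into subspaces of equal dimension, such that $S\oplus R$ and $S\oplus R'$ are both $d$-good.*

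*Proof.* (i) Let $f_i=\sum_la_{il}r_l$. Take a standard Gaussian vector $\xi\in\mathbb R^n$, and put $t=(\operatorname{sign}\xi_l)_l$ and $g_i=\sum_la_{il}\xi_l$. This coupling gives the matrix $\sqrt{2/\pi}\,I_k$. Mix it with the independent coupling, with weights $\delta$ and $1-\delta$.

(ii) Take $N$ large and divisible by $3\cdot2^d$, and rotate a fixed decomposition at random. With positive probability, both subspaces satisfy the conclusion of Lemma 2. We show that any such subspace $V$ is $d$-good.

Let $f_1,\dots,f_k\in V$ be orthonormal, with $k\le d$. Define signs $\sigma_1,\dots,\sigma_k$ on $\Omega$ recursively. Split each level set of $(\sigma_1,\dots,\sigma_{i-1})$ into two equal halves according to the values of $f_i$, breaking ties arbitrarily. Put $\sigma_i=1$ on the upper half and $\sigma_i=-1$ on the lower half.

The $\sigma_i$ are independent symmetric signs. If $m_i$ is a median of $f_i$ on each of these level sets, then $\mathbb Ef_i\sigma_i=\|f_i-m_i\|_1$. Apply (3.1) with $r=(\sigma_1,\dots,\sigma_l)$ to get
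$$\sum_{i\le l}\mathbb Ef_i\sigma_i\ge\delta l\qquad(l\le k).$$
Put $g_i=\sigma_i(t)|\xi_i|$, where $\xi$ is a standard Gaussian vector independent of $t$. Then $g$ is standard Gaussian. Summation by parts gives
$$\sum_i\lambda_i\,\mathbb Ef_i(t)g_i\ge c\sum_i\lambda_i\qquad\text{whenever }\lambda_1\ge\dots\ge\lambda_k\ge0.\tag{3.2}$$

Now let $\mathcal M$ be the set of matrices $(\mathbb Ef_i(t)g_j)$ arising from all couplings. It is convex and compact. Indeed, a coupling is given by the functions $\mathbb P(t=\omega\mid g)$, $\omega\in\Omega$. These range over a weak\* compact convex subset of $(L_\infty)^\Omega$, on which the matrix depends linearly and weak\* continuously.

Let $M=\sum_i\lambda_ia_ib_i^{\mathsf T}$ be the singular value decomposition of an arbitrary $k\times k$ matrix, with $\lambda_1\ge\dots\ge\lambda_k\ge0$. Apply (3.2) to the orthonormal functions $f_i'=\langle a_i,(f_1,\dots,f_k)\rangle$, obtaining a Gaussian vector $g'$. Put $g=\sum g_i'b_i$. Then
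$$\sum_{i,j}M_{ij}\,\mathbb Ef_ig_j=\sum_i\lambda_i\,\mathbb Ef_i'g_i'\ge c\sum_i\lambda_i\ge c\operatorname{tr}M.$$
So no linear functional strictly separates $cI_k$ from $\mathcal M$. Hence $cI_k\in\mathcal M$. ∎

**Proposition 4.** *If $V$ is $d$-good, $\dim E\le d$ and $F\in V\otimes E$, then $\ell(F)\lesssim\sqrt{C(E)}\,\|F\|_1$.*

*Proof.* Write $F=\sum_{i\le k}f_ix_i$ with $k\le d$ and $f_i\in V$ orthonormal. Take the coupling in the definition, and let $\psi(g)$ be the odd part of $\mathbb E(F(t)\mid g)$. Then $\|\psi\|_1\le\|F\|_1$, and $\|x^*\psi\|_2\le\|x^*F\|_2$ for all $x^*$.

The degree-one part of $\psi$ is $cG$, where $G=\sum g_ix_i$. All its other components have degree at least 3. Thus
$$P_\varepsilon\psi=\varepsilon cG+Z,\qquad\text{where }\ \mathbb E\,x^*(Z)^2\le\varepsilon^6\,\mathbb E\,x^*(F)^2\ \text{ for all }x^*.$$
By (2.1) and (2.2), $\mathbb E\|Z\|\le C(E)\varepsilon^3\ell(F)$. Since $\mathbb E\|G\|=\ell(F)$,
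$$\varepsilon c\,\ell(F)\le\|F\|_1+C(E)\varepsilon^3\ell(F).$$
Take $\varepsilon^2=c/(2C(E))$. ∎

The case $E=\mathbb R$ gives a universal $\kappa\ge1$ such that
$$\|f\|_1\le\|f\|_2\le\kappa\|f\|_1\qquad\text{for all }f\text{ in a good subspace}.\tag{3.3}$$

Call two good subspaces $V\subset L_2(\Omega)$ and $H\subset L_2(\Omega')$ *compatible* if $V$ is $|\Omega'|$-good or $H$ is $|\Omega|$-good.

**Proposition 5 (splitting).** *There is a universal $K\ge1$ with the following property. Let $V$ and $H$ be compatible, and let $b\in V\otimes\mathbb R^{\Omega'}+\mathbb R^\Omega\otimes H$. Then $b=v+h$, where $v\in V\otimes\mathbb R^{\Omega'}$, $h\in\mathbb R^\Omega\otimes H$, and, in $L_1(\Omega\times\Omega')$,*
$$\|v\|_1+\|h\|_1\le K\|b\|_1.$$

*Proof.* The statement is symmetric, so assume that $V$ is $|\Omega'|$-good. Let $Q:L_1(\Omega')\to E=L_1(\Omega')/H$ be the quotient map. By (3.3) and Lemma 1, $C(E)\lesssim1$.

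Regard $b$ as a function $\Omega\to L_1(\Omega')$. Then $Qb\in V\otimes E$, so Proposition 4 gives $\ell(Qb)\lesssim\|b\|_1$. Write $Qb=\sum f_iy_i$ with $f_i\in V$ orthonormal. Lift the $y_i$ to vectors $x_i\in L_1(\Omega')$ by Lemma 1, and put $v=\sum f_ix_i$. By (2.2),
$$\|v\|_1\lesssim\ell(v)\lesssim\ell(Qb)\lesssim\|b\|_1.$$
Finally, $h=b-v$ takes values in $H$. ∎

## 4. Towers of pushouts

Put $\eta=1/(2K)\le1/2$. A *tower* indexed by a set $J\subset\{1,2,\dots\}$ is a sequence of finite-dimensional spaces built as follows. Start with $X_0=\{0\}$. If $j\notin J$, put $X_j=X_{j-1}$. If $j\in J$, choose a good subspace $H_j\subset L_2(\Omega_j)$ and a linear map $u_j:H_j\to X_{j-1}$ with $\|u_jh\|\le\eta\|h\|_1$. Put $L^{(j)}=L_1(\Omega_j)$ and
$$X_j=\big(X_{j-1}\oplus_1L^{(j)}\big)\big/\{(-u_jh,h):h\in H_j\}.$$
Since $\|x-u_jh\|+\|h\|_1\ge\|x\|$, the natural map $X_{j-1}\to X_j$ is isometric. We treat it as an inclusion. The *limit* $X$ of the tower is the completion of $\bigcup X_j$.

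Let $q_j:L^{(j)}\to X_j$ be the natural contraction. The following facts are immediate from the definition of the quotient.

* **(T1)** Every $y\in X_j$ can be written as $a+q_jb$, with $a\in X_{j-1}$ and $\|y\|=\|a\|+\|b\|_1$.
* **(T2)** $q_jb\in X_{j-1}$ if and only if $b\in H_j$. In that case $q_jb=u_jb$.
* **(T3)** $\operatorname{dist}(x,q_jL^{(j)})=\operatorname{dist}(x,u_jH_j)$ for $x\in X_{j-1}$. Hence $X_j/q_jL^{(j)}$ is isometric to $X_{j-1}/u_jH_j$.

In this section $X$ is the limit of an arbitrary tower.

**Lemma 6 (descent).** *Let $k\ge0$. Let $V\subset L_2(\Omega)$ be good and compatible with $H_j$ for every $j\in J$ with $j>k$. Then every $F\in V\otimes X$ can be written as $F'+F''$, where*
$$F'\in V\otimes X_k,\qquad\|F'\|_1\lesssim\|F\|_1,\qquad\pi_2(\widehat{F''})\lesssim\|F\|_1.$$
*In particular, if $k=0$, then $\pi_2(\widehat F)\lesssim\|F\|_1$.*

*Proof.* Approximate the finitely many coefficients of $F$ by vectors in $\bigcup X_m$, and absorb the error in $F''$. We may thus assume that $F\in V\otimes X_m$ for some $m>k$.

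Put $F_m=F$. We define $F_j\in V\otimes X_j$ by downward induction, until $j=k$. If $j\notin J$, put $F_{j-1}=F_j$.

Let $j\in J$. Applying (T1) at each point of $\Omega$, write
$$F_j=a+q_jb,\qquad a:\Omega\to X_{j-1},\quad b:\Omega\to L^{(j)},\qquad\|F_j\|_1=\|a\|_1+\|b\|_1.$$
For $f\in V^\perp$ we have $q_j\widehat bf=-\widehat af\in X_{j-1}$, so $\widehat bf\in H_j$ by (T2). Thus $b\in V\otimes L^{(j)}+V^\perp\otimes H_j$. Split $b=v_j+h$ by Proposition 5, and put
$$F_{j-1}=F_j-q_jv_j=a+u_jh.$$
The first expression lies in $V\otimes X_j$, and the second takes values in $X_{j-1}$. So $F_{j-1}\in V\otimes X_{j-1}$. Moreover,
$$\|F_{j-1}\|_1\le\|a\|_1+\eta K\|b\|_1=\|F_j\|_1-\tfrac12\|b\|_1,$$
and hence $\|v_j\|_1\le2K\big(\|F_j\|_1-\|F_{j-1}\|_1\big)$.

Put $F'=F_k$ and $F''=\sum_jq_jv_j$. Then $\|F'\|_1\le\|F\|_1$. The last estimate telescopes to $\sum_j\|v_j\|_1\le2K\|F\|_1$.

It remains to check that $\pi_2(\widehat v)\le\kappa\|v\|_1$ for $v\in V\otimes L^{(j)}$. Let $\|w:\ell_2^n\to L_2(\Omega)\|\le1$. Each function $v(\cdot,s)$, $s\in\Omega_j$, lies in $V$. By Minkowski's inequality and (3.3),
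$$\Big(\sum_i\|\widehat vwe_i\|_1^2\Big)^{1/2}\le\mathbb E_s\Big(\sum_i\langle v(\cdot,s),we_i\rangle^2\Big)^{1/2}\le\mathbb E_s\|v(\cdot,s)\|_2\le\kappa\|v\|_1.\qquad∎$$

**Corollary 7.** *Every $v:\ell_2^n\to X$ satisfies $\pi_2(v)\lesssim\mathbb E\|\sum r_ive_i\|$. In particular, $X$ has cotype 2 and $C(X)\lesssim1$.*

*Proof.* By Proposition 3(i), $\mathrm{Rad}_n$ is compatible with every good subspace. Apply Lemma 6 with $k=0$ to $F=\sum r_ive_i$. For the last assertion, use $\mathbb E\|\sum r_ix_i\|\le\sqrt{\pi/2}\,\mathbb E\|\sum g_ix_i\|$. ∎

**Lemma 8.** *$X$ has the Schur property: its weakly null sequences are norm null.*

*Proof.* We claim that if $y_1,\dots,y_n\in X_m$ and $y=\sum y_i\in X_k$, where $m\ge k$, then
$$\sum\|y_i\|\ge\|y\|+\tfrac12\sum\operatorname{dist}(y_i,X_k).\tag{4.1}$$
We use induction on $m$, for all $n$ at once. The case $m=k$ is the triangle inequality, and steps $m\notin J$ are trivial. For $m\in J$ with $m>k$, write $y_i=a_i+q_mb_i$ as in (T1). Then $b=\sum b_i\in H_m$ by (T2). The inductive hypothesis for $a_1,\dots,a_n,u_mb$ gives
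$$\sum\|a_i\|+\eta\sum\|b_i\|_1\ge\|y\|+\tfrac12\sum\operatorname{dist}(y_i,X_k)-\tfrac12\sum\|b_i\|_1.$$
Since $\eta\le1/2$, this proves (4.1).

Suppose that the lemma fails. Then there is a normalized weakly null sequence $(y_n)$ in $\bigcup X_m$. Since $X_k$ is finite-dimensional, $\liminf_n\operatorname{dist}(y_n,X_k)\ge1/2$ for each $k$.

By Mazur's theorem, every tail of every subsequence has convex combinations $e=\sum p_ny_n$ of arbitrarily small norm. Given $x\in X_k$ and $t\in\mathbb R$, apply (4.1) to the vectors $p_n(x+ty_n)$ together with $-te$. We obtain
$$\liminf_n\|x+ty_n\|\ge\|x\|+|t|/4.$$
Choose $\varepsilon_n\in(0,1)$ with $\prod(1-\varepsilon_n)\ge1/2$. By finite-dimensional compactness we can select a subsequence $(z_n)$ such that
$$\|x+tz_n\|\ge(1-\varepsilon_n)\big(\|x\|+|t|/4\big)\qquad\big(x\in\operatorname{span}(z_1,\dots,z_{n-1}),\ t\in\mathbb R\big).$$
Then $\|\sum t_nz_n\|\ge\frac18\sum|t_n|$. A sequence equivalent to the basis of $\ell_1$ is not weakly null, so we have a contradiction. ∎

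## 5. The spaces

### The building blocks

We first choose, once and for all, sets $\Omega_j$, subspaces $H_j\subset L_2(\Omega_j)$ and orthonormal functions $s_{j,1},\dots,s_{j,j}\in H_j$.

* For odd $j$, let $\Omega_j=\{-1,1\}^j$, $H_j=\mathrm{Rad}_j$ and $s_{j,i}=r_i$.
* For even $j$, let $d_j=\sum_{i<j}|\Omega_i|$. By Proposition 3(ii), choose $L_2(\Omega_j)=S_j\oplus R_j\oplus R_j'$ with $\dim S_j\ge j$, such that
$$H_j=S_j\oplus R_j\qquad\text{and}\qquad V_j=S_j\oplus R_j'=R_j^\perp$$
are $d_j$-good. Choose the $s_{j,i}$ in $S_j$.

The key property of these choices is:
$$\text{if }k\text{ is even and }j\ne k,\text{ then }V_k\text{ is compatible with }H_j.\tag{5.1}$$
For odd $j$ this follows from Proposition 3(i). For even $j<k$, the space $V_k$ is $|\Omega_j|$-good. For even $j>k$, the space $H_j$ is $|\Omega_k|$-good.

### The gluing maps

Let $\alpha$ be an infinite set of positive even integers. Let $J$ be the union of $\alpha$ and the positive odd integers. Assign to each $j\in J$ a triple $(m,n,l)$ of positive integers. Do this so that every triple is assigned to infinitely many odd $j$ and to infinitely many $j\in\alpha$.

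We build a tower indexed by $J$, with the subspaces $H_j$ above. As soon as $X_m$ is built, choose for each $n$ a dense sequence $(w_{m,n,l})_l$ in the set of contractions $\ell_2^n\to X_m$.

Put $\theta=\eta/\kappa$. Suppose that $j\in J$ carries the triple $(m,n,l)$. If $m<j$ and $n\le j$, put $w=w_{m,n,l}$ and
$$u_jh=\theta\sum_{i=1}^n\langle h,s_{j,i}\rangle\,we_i\qquad(h\in H_j).$$
We then say that $w$ is *used at step $j$*. Otherwise put $u_j=0$. By (3.3), $\|u_jh\|\le\theta\|h\|_2\le\eta\|h\|_1$, as required.

Let $X(\alpha)$ be the limit of this tower. It is separable. It is infinite-dimensional, since the dimension increases by $2^j-j$ at each odd step $j$. It has cotype 2 and the Schur property, by Section 4.

Let $\mathcal W$ be the set of all the maps $w_{m,n,l}$. For each $n$, every contraction $\ell_2^n\to X(\alpha)$ is a limit of members of $\mathcal W$. Each $w\in\mathcal W$ is used at infinitely many odd steps and at infinitely many steps in $\alpha$.

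For $j\in J$, define $\Psi_j:\Omega_j\to X(\alpha)$ by $\Psi_j(t)=q_j(|\Omega_j|1_{\{t\}})$. Then $\widehat{\Psi_j}=q_j$ as linear maps. If $w:\ell_2^n\to X(\alpha)$ is used at step $j$, then
$$\|\Psi_j\|_\infty\le1,\qquad\widehat{\Psi_j}\,s_{j,i}=\theta\,we_i\quad(i\le n).\tag{5.2}$$
For $k\in\alpha$, the map $u_k$ vanishes on $R_k$. By (T2), so does $q_k$. Therefore
$$\Psi_k\in V_k\otimes X(\alpha)\qquad(k\in\alpha).\tag{5.3}$$

## 6. Reduction to 2-summing operators

**Proposition 9.** *If $\alpha\cap\beta$ is finite, every operator $T:X(\alpha)\to X(\beta)$ satisfies $\pi_2(T)\lesssim\|T\|$.*

*Proof.* Let $w$ belong to the family $\mathcal W$ of $X(\alpha)$. It is used at some step $k\in\alpha\setminus\beta$. By (5.2) and (5.3), the function $F=T\Psi_k$ lies in $V_k\otimes X(\beta)$, and $\|F\|_1\le\|T\|$.

By (5.1), $V_k$ is compatible with every $H_j$ in the tower of $X(\beta)$. Lemma 6 gives $\pi_2(\widehat F)\lesssim\|T\|$. Since $\widehat Fs_{k,i}=\theta Twe_i$, we get $(\sum\|Twe_i\|^2)^{1/2}\lesssim\|T\|$. The density of $\mathcal W$ finishes the proof. ∎

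For an operator on a single space, the descent must stop at step $k$. We handle that step by passing to a quotient.

Call a finite sequence $(x_i)_{i\le n}$ *Euclidean* if
$$|a|/12\le\Big\|\sum a_ix_i\Big\|\le|a|\qquad(a\in\mathbb R^n).$$

**Proposition 10.** *Let $T$ be an operator on $X=X(\alpha)$. Every Euclidean sequence $(x_i)_{i\le n}$ in $X$ satisfies*
$$\Big(\sum_i\operatorname{dist}\big(Tx_i,\operatorname{span}(x_1,\dots,x_n)\big)^2\Big)^{1/2}\lesssim\|T\|.\tag{6.1}$$

*Proof.* Assume that $\|T\|\le1$. The left side is continuous on linearly independent $n$-tuples. So it suffices to treat $x_i=we_i$, where $w\in\mathcal W$ satisfies $\|wa\|\ge|a|/24$ for all $a$. Put $Y=w(\ell_2^n)$.

Let $k\in\alpha$ be a step at which $w$ is used, so that $u_kH_k=Y$. Put $F=T\Psi_k\in V_k\otimes X$. By (5.1) and Lemma 6,
$$F=F'+F'',\qquad F'\in V_k\otimes X_k,\qquad\|F'\|_1\lesssim1,\qquad\pi_2(\widehat{F''})\lesssim1.$$

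Let $Q:X\to X/q_kL^{(k)}$ be the quotient map, and let $E=Q(X_k)$. By (T3), $E$ is isometric to $X_{k-1}/Y$. Hence
$$\dim E\le\dim X_{k-1}\le d_k.$$
Also $C(E)\lesssim1$, by Corollary 7 and Lemma 1 with $D=24$.

Since $V_k$ is $d_k$-good, Proposition 4 applies to $QF'\in V_k\otimes E$. Together with (2.3), it gives $\pi_2(Q\widehat{F'})\lesssim1$. Therefore $\pi_2(Q\widehat F)\lesssim1$. Evaluating at the orthonormal functions $s_{k,i}$ and using (5.2), we obtain
$$\sum_i\operatorname{dist}\big(Tx_i,q_kL^{(k)}\big)^2\lesssim1.\tag{6.2}$$

Now let $k\to\infty$ through the steps in $\alpha$ at which $w$ is used. If $y\in\bigcup X_m$, then (T3) shows that $\operatorname{dist}(y,q_kL^{(k)})=\operatorname{dist}(y,Y)$ for all large such $k$. By density, $\operatorname{dist}(y,q_kL^{(k)})\to\operatorname{dist}(y,Y)$ for every $y\in X$. So (6.2) implies (6.1). ∎

The next result does not use the construction.

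**Proposition 11.** *Let $T$ be an operator on an infinite-dimensional Banach space $X$. Suppose that the left side of (6.1) is at most $M$ for every Euclidean sequence. Then $\pi_2(T-\lambda I)\le784M$ for some scalar $\lambda$.*

*Proof.* **Step 1.** *For every Euclidean sequence $(x_i)_{i\le n}$ there are scalars $\lambda_i$ with*
$$\Big(\sum\|Tx_i-\lambda_ix_i\|^2\Big)^{1/2}\le49M.\tag{6.3}$$

Write $Tx_i=\sum_ja_{ij}x_j+y_i$ with $\sum\|y_i\|^2\le M^2$. If $i\in\Gamma\subset\{1,\dots,n\}$, then
$$\tfrac1{12}\Big(\sum_{j\notin\Gamma}a_{ij}^2\Big)^{1/2}\le\operatorname{dist}\big(Tx_i,\operatorname{span}(x_j:j\in\Gamma)\big)+\|y_i\|.$$
The sequence $(x_j)_{j\in\Gamma}$ is also Euclidean, so $\sum_{i\in\Gamma,\,j\notin\Gamma}a_{ij}^2\le(24M)^2$. Averaging over all subsets $\Gamma$ gives $\sum_{i\ne j}a_{ij}^2\le(48M)^2$. Thus (6.3) holds with $\lambda_i=a_{ii}$.

**Step 2: choice of $\lambda$.** Let $Z\subset X$ be a closed subspace of finite codimension, let $n\ge1$, and let $\varepsilon>0$. Let $\Lambda(Z,n,\varepsilon)$ be the set of scalars $\lambda$ for which there are $z_1,\dots,z_n\in Z$ with
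$$|a|/2\le\Big\|\sum a_iz_i\Big\|\le|a|\quad(a\in\mathbb R^n),\qquad\|Tz_i-\lambda z_i\|\le\varepsilon\quad(i\le n).\tag{6.4}$$
Its elements satisfy $|\lambda|\le\|T\|+2\varepsilon$.

This set is nonempty. Indeed, Dvoretzky's theorem gives arbitrarily long sequences in $Z$ satisfying the first condition in (6.4). By Step 1, all but at most $(98M/\varepsilon)^2$ of their terms satisfy $\|Tz_i-\lambda_iz_i\|\le\varepsilon/2$. The corresponding $\lambda_i$ lie in a fixed bounded interval. If the sequence is long enough, $n$ of them lie within $\varepsilon/2$ of a single number.

The sets $\Lambda(Z,n,\varepsilon)$ form a family directed downwards by inclusion. By compactness their closures have a common point $\lambda$. The closure of $\Lambda(Z,n,\varepsilon/2)$ lies in $\Lambda(Z,n,\varepsilon)$, so $\lambda$ belongs to all the sets. Put $T_0=T-\lambda I$.

**Step 3: $T_0$ is 2-summing.** Let $x_1,\dots,x_n$ satisfy $\|\sum a_ix_i\|\le|a|$ for all $a$. Let $E$ be the span of the $x_i$ and the $T_0x_i$. Choose finitely many norm-one functionals that norm $E$ up to a factor 2, and let $Z$ be the intersection of their kernels. Then
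$$\|x\|\le2\|x+z\|,\qquad\|z\|\le3\|x+z\|\qquad(x\in E,\ z\in Z).\tag{6.5}$$

Given $\varepsilon>0$, choose $z_1,\dots,z_n\in Z$ as in (6.4). By (6.5), the sequence $((x_i+z_i)/2)_i$ is Euclidean. By Step 1 and the bound $\|T_0z_i\|\le\varepsilon$, there are scalars $\mu_i$ such that the numbers
$$\rho_i=\|(T_0x_i-\mu_ix_i)-\mu_iz_i\|$$
satisfy $(\sum\rho_i^2)^{1/2}\le98M+\varepsilon\sqrt n$.

By (6.5), $\|T_0x_i-\mu_ix_i\|\le2\rho_i$ and $|\mu_i|/2\le3\rho_i$. Hence $\|T_0x_i\|\le8\rho_i$. Letting $\varepsilon\to0$ gives $(\sum\|T_0x_i\|^2)^{1/2}\le784M$. ∎

## 7. From 2-summing to nuclear

This is where the odd steps of the construction are used.

**Proposition 12.** *Let $X=X(\alpha)$ and $Y=X(\beta)$, where $\alpha=\beta$ is allowed. Every 2-summing operator $T:X\to Y$ is nuclear, and $\nu(T)\lesssim\pi_2(T)$.*

*Proof.* We first show that
$$\nu(BA)\lesssim\|B\|\,\pi_2(A)\qquad\text{for }A:X\to\ell_2^n,\quad B:\ell_2^n\to Y.\tag{7.1}$$
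Normalize so that $\|B\|=\pi_2(A)=1$, and put $\Omega=\{-1,1\}^n$.

*There is $\Psi:\Omega\to Y$ with $\|\Psi\|_\infty\lesssim1$ and $\mathbb E(r_i\Psi)=Be_i$.* Choose $w:\ell_2^n\to Y$ in the family $\mathcal W$ of $Y$ with $\sum\|Be_i-we_i\|\le1$. It is used at some odd step $j\ge n$. By (5.2), we can take
$$\Psi=\theta^{-1}\,\mathbb E(\Psi_j\mid r_1,\dots,r_n)+\sum_ir_i(Be_i-we_i).$$

*There is an odd function $\Phi:\Omega\to X^*$ with $\|\Phi\|_\infty\lesssim1$ and $\mathbb E(r_i\Phi)=A^*e_i$.* Given $x_1,\dots,x_n\in X$, define $v:\ell_2^n\to X$ by $ve_i=x_i$. By Corollary 7,
$$\Big|\sum_i\langle Ax_i,e_i\rangle\Big|=|\operatorname{tr}(Av)|\le\pi_2(v)\lesssim\Big\|\sum r_ix_i\Big\|_{L_1(\Omega;X)}.$$
Extend this functional from $\mathrm{Rad}_n\otimes X$ to $L_1(\Omega;X)$ by the Hahn–Banach theorem. Let $\Phi$ be the odd part of the function representing the extension.

Let $O\subset L_2(\Omega)$ be the space of odd functions. Define $A':X\to O$ by $(A'x)(t)=\Phi(t)(x)$. Then $\pi_2(A')\le\|\Phi\|_\infty$. If $\mathcal R$ is the orthogonal projection onto $\mathrm{Rad}_n$, then $BA=\widehat\Psi\mathcal RA'$. Hence
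$$BA=\varepsilon^{-1}\widehat\Psi P_\varepsilon A'+B'A',\qquad\text{where }B'=\widehat\Psi\,(\mathcal R-\varepsilon^{-1}P_\varepsilon)\big|_O.$$
The operator $\widehat\Psi P_\varepsilon A'$ equals $\mathbb E_t\big[(P_\varepsilon\Phi)(t)\otimes\Psi(t)\big]$. Its nuclear norm is therefore at most $\|\Phi\|_\infty\|\Psi\|_\infty$. Odd functions have only Walsh degrees $1,3,5,\dots$, so $\|B'\|\le\varepsilon^2\|\Psi\|_\infty$.

Fix a sufficiently small universal $\varepsilon$ and undo the normalization. We have shown that $BA=N+B'A'$, where $B'A'$ again factors through a finite-dimensional Hilbert space, and
$$\nu(N)\lesssim\|B\|\pi_2(A),\qquad\|B'\|\pi_2(A')\le\tfrac12\|B\|\pi_2(A).$$
Iterate this decomposition. The nuclear norms of the successive terms $N$ are bounded by a geometric series, and the remainders tend to zero in operator norm. This proves (7.1).

Now let $T$ be 2-summing. Factor it as $T=BA$ through a Hilbert space $\mathcal H$, with $\|B\|\pi_2(A)\le\pi_2(T)$. Since $\mathcal H$ is reflexive and $Y$ has the Schur property, $B$ is compact. A compact operator defined on a Hilbert space is approximable. So $B=\sum_lB_l$, with each $B_l$ of finite rank and $\sum\|B_l\|\le2\|B\|$.

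Let $\Pi_l$ be the orthogonal projection onto the finite-dimensional space $(\ker B_l)^\perp$. Applying (7.1) to $B_lA=B_l(\Pi_lA)$ gives $\nu(B_lA)\lesssim\|B_l\|\pi_2(A)$. Summing over $l$ completes the proof. ∎

## 8. Proof of the Theorem

Take a family of continuum many infinite sets of positive even integers, any two of which have finite intersection. The corresponding spaces $X(\alpha)$ are separable and infinite-dimensional, and have cotype 2 and the Schur property. Part (a) follows from Propositions 10, 11 and 12. Part (b) follows from Propositions 9 and 12. This proves the real case.

For complex scalars, use the complexifications $X(\alpha)\oplus iX(\alpha)$, with norm
$$\|x+iy\|=\sup_\phi\|x\cos\phi+y\sin\phi\|.$$
They retain cotype 2 and the Schur property. A complex-linear operator $T$ between two of them has the form $(T_1)_{\mathbb C}+i(T_2)_{\mathbb C}$, where $T_1,T_2$ are real operators of norm at most $\|T\|$. Complexifying a nuclear representation term by term shows that $\nu(N_{\mathbb C})\le2\nu(N)$. So (a) and (b) follow from the real case applied to $T_1$ and $T_2$. ∎

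**Remarks.**

1. The nuclear operators are contained in every Banach operator ideal, so the Theorem is optimal among such ideals.

2. Any infinite-dimensional space satisfying (a) fails the approximation property. By the Kadets–Snobar theorem it has projections $P$ of rank $n$ and norm at most $\sqrt n$. The approximation property would give $n=\operatorname{tr}P\le\nu(P)\le C\sqrt n$ for all $n$.

3. Our spaces are Schur spaces, so they contain $\ell_1$. The Theorem does not decide whether there are reflexive examples. Nor does it decide whether one can take $Y=X^*$ in Grothendieck's problem, which is a question of Pietsch (see [JJ]).
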